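\documentclass[a4paper]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[a4paper,left=3cm,right=3cm,top=4cm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Lipschitz Estimates for Elliptic Systems\\ with Coefficients in the Wiener Algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

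\begin{abstract}
Let the coefficient field of a uniformly elliptic system $-\dv(A\nabla u)=f$ be the Fourier transform of a finite measure. We show that solutions are Lipschitz continuous, in the interior and up to a $C^{1,\alpha}$ boundary with Dirichlet data. The bound depends on $A$ only through the ellipticity and the total variation of the measure, which need not be small. Consequently, uniform Lipschitz estimates hold in almost periodic homogenization for every coefficient with an absolutely convergent Fourier series, whatever its frequencies. This answers a question of Armstrong and Shen for that class. Infinite sums of H\"older quasi-periodic fields are covered as well.
\end{abstract}

\medskip
{\noindent\small{\bf Keywords.} Elliptic systems, Lipschitz estimates, almost periodic homogenization, Wiener algebra, random sampling.}\par
{\noindent\small{\bf MSC 2020.} 35B27, 35B65, 35J47, 42A75.}

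\tableofcontents

\section{Introduction}

In 1987 Avellaneda and Lin \cite{AL} discovered that periodicity can replace smoothness in the gradient estimate for elliptic systems
\begin{equation}\label{eq}
-\dv(A\nabla u)=f .
\end{equation}
Here $u$ maps an open subset of $\R^d$, $d\ge2$, into $\C^N$. For some $\lambda\in(0,1)$, the linear maps $A(x)$ on $\C^{N\times d}$ satisfy\footnote{The upper bound is a normalization. The symbol $|\cdot|$ denotes the Hermitian norm on $\C^{N\times d}$ and the associated operator norm. No symmetry is assumed.}
\begin{equation}\label{ell}
\re\langle A(x)\zeta,\zeta\rangle\ge\lambda|\zeta|^2,\qquad |A(x)|\le1 .
\end{equation}
It is classical that $\nabla u$ is locally bounded when $A$ is Dini continuous and $f$ is regular enough, see e.g.\ \cite{Li}. That bound degenerates if $A(x)$ is replaced by $A(x/\eps)$ and $\eps\to0$. The theorem of Avellaneda and Lin states that there is nevertheless a bound independent of $\eps$ when $A$ is periodic and H\"older continuous.

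We consider a hypothesis of a different kind. Let $\W$ be the Wiener (or Fourier--Stieltjes) algebra of fields
\[
A(x)=\int_{\R^d}e^{i\xi\cdot x}\,d\mu(\xi),\qquad \|A\|_{\W}:=|\mu|(\R^d)<+\infty ,
\]
where $\mu$ is a matrix-valued measure. This norm is invariant under dilations, so it controls no modulus of continuity. It also imposes nothing on the position or the number of the frequencies. Our main result is that it controls the gradient.

\begin{thm}\label{main}
Let $A$ satisfy \eqref{ell} and $\|A\|_\W\le K$, where $K\ge2$. Let $p>d$ and let $u\in H^1(B_R)$ solve \eqref{eq} in the ball $B_R$. Then
\begin{equation}\label{int}
\|\nabla u\|_{L^\infty(B_{R/2})}\le e^{CK^2\log^2K}\Big(R^{-1-d/2}\|u\|_{L^2(B_R)}+R^{1-d/p}\|f\|_{L^p(B_R)}\Big),
\end{equation}
where $C$ depends only on $d,N,\lambda,p$.
\end{thm}

\begin{thm}\label{bdry}
Let $A,K,p$ be as above and let $\Omega$ be a bounded $C^{1,\alpha}$ domain, $0<\alpha\le1$. Let $g\in C^{1,\alpha}(\R^d)$ and let $u\in g+H^1_0(\Omega)$ solve \eqref{eq} in $\Omega$. Then
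\begin{equation}\label{glob}
\|\nabla u\|_{L^\infty(\Omega)}\le e^{CK^2\log^2K}\big(\|f\|_{L^p(\Omega)}+\|g\|_{C^{1,\alpha}}\big),
\end{equation}
where $C$ depends only on $d,N,\lambda,p,\alpha,\Omega$.
\end{thm}

The question behind these statements goes back to the work of Armstrong and Shen on almost periodic coefficients. It involves the modulus
\[
\rho(R):=\sup_{y\in\R^d}\ \inf_{|z|\le R}\|A(\cdot+y)-A(\cdot+z)\|_{L^\infty}.
\]

\begin{thm}[Theorem 1.1 in \cite{AS}]\label{ASthm}
Let $A$ be real, uniformly elliptic and H\"older continuous, and assume that $\rho(R)\le C_0(\log R)^{-s}$ for $R\ge2$ and some $s>5/2$. Then the solutions of the Dirichlet problem for $-\dv(A(x/\eps)\nabla\,\cdot\,)$ in a bounded $C^{1,\alpha}$ domain, with data in $L^p$, $p>d$, and $C^{1,\beta}$, are Lipschitz continuous uniformly in $\eps>0$.
\end{thm}

In the introduction of \cite{AS} it is asked whether the decay of $\rho$ can be weakened substantially, and whether the estimate holds for general almost periodic coefficients. Theorem \ref{bdry} and the dilation invariance of $\|\cdot\|_\W$ show that, for absolutely convergent Fourier series, both the decay and the H\"older continuity can be dropped altogether.

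\begin{cor}\label{cor}
Let $A(y)=\sum_{l\ge1}A_le^{i\xi_l\cdot y}$ satisfy \eqref{ell}, with arbitrary $\xi_l\in\R^d$ and $\sum_l|A_l|\le K$. Then \eqref{int} and \eqref{glob} hold for the coefficients $A(x/\eps)$, for all $\eps>0$.
\end{cor}

The plane waves may be replaced by arbitrary H\"older profiles.

\begin{thm}\label{sums}
Let $m\ge1$, $0<\tau\le1$, and let
\[
A(x)=\sum_{l\ge1}F_l(M_lx),\qquad \sum_{l\ge1}\|F_l\|_{C^\tau(\T^m)}\le K,
\]
satisfy \eqref{ell}, where the $M_l$ are arbitrary real $m\times d$ matrices. Then \eqref{int} and \eqref{glob} hold, with the exponential factor replaced by a constant depending on the same parameters and on $m,\tau,K$.
\end{thm}

Let us compare these results with the literature. Uniform H\"older estimates hold for all uniformly almost periodic coefficients \cite{Shen}, and Theorem \ref{ASthm} was extended to discontinuous coefficients, at large scales, in \cite{Zhuge}. For finitely many periodic scales, Lipschitz estimates were proved in \cite{NSX} under a separation condition. Niu and Zhuge removed that condition for H\"older estimates \cite{NZ1} and for $W^{1,p}$ estimates \cite{NZ2}, and conjectured the Lipschitz estimate. The Lipschitz estimate for quasi-periodic coefficients with arbitrary frequencies is the subject of the recent preprint \cite{NWXZ}. The last four works concern a fixed finite number of scales or basic frequencies. This corresponds to a single summand in Theorem \ref{sums}, and we claim no novelty for that case. Infinitely many scales are treated by Shen, Xu and Zhuge \cite{SXZ}, whose Lipschitz estimates require quantitative scale separation.

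The new point here is that infinitely many unseparated scales are allowed, under the sole condition that their amplitudes be summable. Corollary \ref{cor} covers smooth fields with $\rho(R)\ge c(\log\log R)^{-2}$, and Theorem \ref{main} covers fields which are not almost periodic at all. We do not treat the Neumann problem, nor almost periodic fields outside the classes above.

When $A$ is close to the identity in $\W$, one can sum a Neumann series in $\W$; see \cite{CHYZ} for perturbative results of this type. This is impossible in general. By a theorem of Wiener and Pitt \cite{WP}, there is a real Fourier--Stieltjes transform $a\ge\lambda$ on $\R$ such that $1/a$ is not one. For $A=a(x_1)I$, the primitive of $1/a(x_1)$ is a solution whose gradient does not belong to $\W$.

We therefore expand the approximate correctors in a Neumann series that converges in $L^2$, as in the work of Meyers \cite{Mey}. We then show that its $j$-th term is summable over all dyadic scales at the price of a factor \emph{polynomial} in $j$. To this end each of the $j$ copies of the coefficient is replaced by an independent average of about $j$ random plane waves. This is Maurey's empirical method \cite{Pis}, applied to Fourier integrals as in \cite{Bar}. The subset sums of the sampled frequencies occupy only polynomially many scales, by a counting lemma of Goemans \cite{Rad}. The classical symmetrization device \cite{LT} handles the dependence of these scales on the sample. The final step is an excess decay argument in the tradition of \cite{AL,ASm,AS}.

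Section \ref{prel} introduces the approximate correctors. Section \ref{samp} contains the sampling inequality, which is applied to the correctors in Section \ref{dini}. Theorems \ref{main}, \ref{bdry} and \ref{sums} are proved in Section \ref{lip}. Section \ref{ex} gives examples; they show that the constant must grow exponentially in $K$ and that integrability of $\widehat A$ cannot be weakened in the Lebesgue scale. A weighted estimate is proved in Section \ref{app}.

\section{Preliminaries}\label{prel}

Unless otherwise stated, constants depend only on $d,N,\lambda$. We write $x=(x',x_d)$, and
\[
\|u\|_r:=\Big(|B_r|^{-1}\int_{B_r}|u|^2\Big)^{1/2},\qquad A_r(y):=A(ry).
\]

\subsection{Superpositions of trigonometric polynomials}

We say that $\eta_1,\dots,\eta_h\in\R^d$ \emph{generate} a matrix-valued trigonometric polynomial $b$ if every frequency of $b$ has the form $\sum_s\epsilon_s\eta_s$ with $\epsilon_s\in\{-1,0,1\}$. Then $b$ has at most $3^h$ coefficients. Each is a mean value of $b(x)e^{-i\xi\cdot x}$, so it has norm at most $\sup|b|$.

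A field $A$ is a \emph{$(K,J)$-superposition} if there is a random trigonometric polynomial $b$, with a random list of $h\ge1$ generators, such that
\[
\sup|b|\le K,\qquad \E\,h^3\le J,\qquad \E\,b(x)=A(x)\quad\text{for all }x .
\]
This property is preserved by translations, dilations, rotations and the passage to the adjoint $A^*$.

\begin{lem}\label{sup}
If $\|A\|_\W\le K$, then $A$ is a $(K,1)$-superposition. The field in Theorem \ref{sums} is a $(CK,C)$-superposition, with $C=C(d,N,m,\tau)$.
\end{lem}

\begin{proof}
Write $d\mu=M\,d\pi$, where $\pi$ is a probability measure and $|M|\le K$. Take $b(x)=M(\xi)e^{i\xi\cdot x}$, where $\xi$ has law $\pi$.

For the second assertion, Jackson's theorem gives $F_l=\sum_{s\ge1}G_{l,s}$, where $G_{l,s}$ is a trigonometric polynomial of degree less than $2^s$ in each variable and
\[
\sup|G_{l,s}|\le w_{l,s}:=C2^{-s\tau}\|F_l\|_{C^\tau}.
\]
The polynomial $G_{l,s}(M_lx)$ is generated by $ms$ vectors, namely the rows of $M_l$ multiplied by $1,2,\dots,2^{s-1}$. Put $W=\sum w_{l,s}\le CK$. Choose $(l,s)$ with probability $w_{l,s}/W$ and take $b=(W/w_{l,s})\,G_{l,s}(M_l\,\cdot)$.
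\end{proof}

\subsection{Approximate correctors}

Let $A$ satisfy \eqref{ell}. Then
\[
V:=I-\lambda A\qquad\text{satisfies}\qquad |V|\le\kappa:=\sqrt{1-\lambda^2}<1 .
\]
Fix $\eps\in(0,1)$, depending only on $\lambda$, with $(1+\eps)(\kappa+\eps)<1$. Let $\cR:=-\nabla\dv(1-\Delta)^{-1}$. This operator acts on $\C^{N\times d}$-valued fields, and its symbol has norm at most $1$. The next lemma is proved in Section \ref{app}.

\begin{lem}\label{weight}
There are $\gamma,\vartheta\in(0,1/4]$ such that the probability measure $d\nu=c\,e^{-\gamma|x|}dx$ satisfies
\begin{align}
\|\cR F\|_{L^s(\nu)}&\le(1+\eps)\|F\|_{L^s(\nu)}\qquad\text{if }\ \tfrac12-\vartheta\le\tfrac1s\le\tfrac12,\label{w1}\\
\|\nabla(1-\Delta)^{-1}F\|_{H^1(B_1)}&\le C\|F\|_{L^2(\nu)}.\label{w2}
\end{align}
\end{lem}

For a constant $P\in\C^{N\times d}$ we define
\begin{equation}\label{defS}
S:=\sum_{j\ge1}(V\cR)^{j-1}VP,\qquad \Theta^{A,P}:=\nabla(1-\Delta)^{-1}S,\qquad \chi^{A,P}:=-\dv(1-\Delta)^{-1}S .
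\end{equation}
The series converges in $L^2(\nu)$ because $\kappa(1+\eps)<1$. We have $\nabla\chi=\cR S$, $S=V(P+\nabla\chi)$ and $(1-\Delta)\chi=-\dv S$. Hence
\begin{equation}\label{corr}
\lambda A(P+\nabla\chi)=P+\nabla\chi-S,\qquad \lambda\dv A(P+\nabla\chi)=\chi,\qquad \nabla S=(1-\Delta)\Theta ,
\end{equation}
and
\begin{equation}\label{corrb}
\|S\|_{L^2(B_1)}+\|\chi\|_{H^1(B_1)}\le C|P| .
\end{equation}
Thus $\chi$ is the usual approximate corrector at unit scale, compare \cite{Shen}.

Let $\psi$ be a $1$-Lipschitz function on the unit ball of $\R^{d-1}$ with $\psi(0)=0$. Put $\psi_r(y'):=\psi(ry')/r$ for $r\le1$, and $D_\psi:=\{x\in B_1:x_d>\psi(x')\}$. The following norm includes the cost of making a function vanish on the graph of $\psi$:
\[
[F]_\psi:=\|F\|_{L^2(B_1)}+\inf\big\{\|\omega\|_{H^1(B_1)}:\ (F-\omega)\mathbf 1_{D_\psi}\in H^1(B_1)\big\}.
\]
It satisfies
\begin{equation}\label{wave}
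[F]_\psi\le2\|F\|_{H^1(B_1)},\qquad [e^{i\eta\cdot x}]_\psi\le C(1+|\eta|)^{1/2}.
\end{equation}
For the first inequality, and for the second when $|\eta|\le1$, take $\omega=F$. For $|\eta|>1$ take $\omega=e^{i\eta\cdot x}(1-|\eta|\,|x_d-\psi(x')|)_+$. This function is $C|\eta|$-Lipschitz and vanishes outside a set of measure $C/|\eta|$.

Finally, with $P$ running over an orthonormal basis of $\C^{N\times d}$, we set
\[
\cE(A,\psi):=\sum_P\big([\Theta^{A,P}]_\psi+[\Theta^{A^*,P}]_\psi\big).
\]
The entries of $-\chi$ are sums of entries of $\Theta$. Therefore, for every $P$,
\begin{equation}\label{chiE}
[\chi^{A,P}]_\psi+[\chi^{A^*,P}]_\psi\le C\,\cE(A,\psi)\,|P| .
\end{equation}

\section{A sampling inequality over all scales}\label{samp}

\subsection{The scales of subset sums}

The following lemma is a vector form of Goemans' lemma \cite{Rad}. We include a proof.

\begin{lem}\label{count}
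Let $\eta_1,\dots,\eta_H\in\R^d$. As $\xi$ runs over the nonzero sums $\sum_s\epsilon_s\eta_s$ with $\epsilon_s\in\{-1,0,1\}$, the integer $\lfloor\log_2|\xi|\rfloor$ takes at most $CH\log(2H)$ values.
\end{lem}

\begin{proof}
At least half of these values have the same parity. Let $L$ be their number, and choose corresponding sums $\xi_1,\dots,\xi_L$ in order of decreasing length. Then $|\xi_{l+1}|\le|\xi_l|/2$, so each $\xi_l$ is longer than all the later ones together. The $2^L$ subset sums of the $\xi_l$ are therefore distinct. Each is a combination of the $\eta_s$ with integer coefficients in $[-L,L]$. Hence $2^L\le(2L+1)^H$, which gives $L\le CH\log(2H)$.
\end{proof}

\subsection{Multilinear expressions}

Put $\sigma(t):=\min(t,t^{-1/2})$ and $\sigma(0):=0$. Fix $j\ge1$ and $q\ge2$. For $k\in\Z$, let $\nu_k$ be a probability measure on $\R^d$ and let $\|\cdot\|_{(k)}$ be the norm of $L^q(\nu_k)$. Let $\Phi_k$ be a function of $j$ matrix fields in $L^q(\nu_k)$ which is a seminorm in each argument. We assume that
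\begin{align}
\Phi_k(V_1,\dots,V_j)&\le\prod_{a=1}^j\|V_a\|_{(k)},\label{H1}\\
\Phi_k(M_1e^{i\xi_1\cdot x},\dots,M_je^{i\xi_j\cdot x})&\le\sigma\big(2^{-k}|\xi_1+\dots+\xi_j|\big)\prod_{a=1}^j|M_a|\label{H2}
\end{align}
for all constant matrices $M_a$. For $V\in\W$, the second bound alone gives $\sum_k\Phi_k(V,\dots,V)\le C\|V\|_\W^j$. The next proposition essentially replaces the Wiener norm by the supremum norm in the $j$-th power.

\begin{prop}\label{key}
Assume \eqref{H1} and \eqref{H2}. Let $V$ be a $(K,J)$-superposition with $K\ge2$ and $|V|\le\kappa$. Then for every integer $n\ge1$,
\[
\sum_{k\in\Z}\Phi_k(V,\dots,V)\le CJ_*\,j^2n\log(2jn)\log K\,\Big(\kappa+C_0K\sqrt{q/n}\Big)^j+6\cdot2^{-j}.
\]
Here $J_*=1$ if $J=1$, and $J_*=2jnJ$ otherwise. The constants $C,C_0$ depend only on $d,N$.
\end{prop}

\begin{proof}
Let $b_{a,l}$ and $b'_{a,l}$, for $1\le a\le j$ and $1\le l\le n$, be independent copies of the random polynomial representing $V$, each with its list of generators. Set
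\[
V_a:=\frac1n\sum_{l}b_{a,l},\qquad V'_a:=\frac1n\sum_{l}b'_{a,l}.
\]
The $V_a$ are independent with mean $V$. Jensen's inequality, applied to one argument at a time, gives
\begin{equation}\label{jensen}
\Phi_k(V,\dots,V)\le\E\,\Phi_k(V_1,\dots,V_j).
\end{equation}

Let $\cF$ be a finite family of polynomials with lists of generators. We denote by $h(\cF)$ the length of the longest list. We denote by $\Xi(\cF)$ the set of all combinations, with coefficients in $\{-1,0,1\}$, of the members of all the lists. Put
\[
t(\cF):=\big(2K3^{h(\cF)}\big)^{-j},\qquad
\cK(\cF):=\big\{k\in\Z:\ \sigma(2^{-k}|\xi|)>t(\cF)\ \text{for some }\xi\in\Xi(\cF)\big\}.
\]
The set $\cK(\cF)$ grows with $\cF$ and does not depend on the order of its members. Let $\cF$ consist of the $b_{a,l}$, and let $\cF^*$ consist of the $b_{a,l}$ and the $b'_{a,l}$. Write $\cK=\cK(\cF)$ and $\cK^*=\cK(\cF^*)$, so that $\cK\subset\cK^*$.

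\medskip\noindent{\bf Claim 1.} $\displaystyle\sum_{k\notin\cK}\Phi_k(V_1,\dots,V_j)\le6\cdot2^{-j}$.

\smallskip\noindent{\bf Proof of Claim 1.} Expand each $V_a$ into plane waves. The norms of its coefficients add up to at most $K3^{h(\cF)}$. A sum $\xi$ of one frequency from each $V_a$ belongs to $\Xi(\cF)$. Hence $\sigma(2^{-k}|\xi|)\le t(\cF)$ for all $k\notin\cK$. Summing two geometric series gives $\sum_{k\notin\cK}\sigma(2^{-k}|\xi|)\le6t(\cF)$. By \eqref{H2}, the sum in the claim is at most $(K3^{h(\cF)})^j\cdot6t(\cF)=6\cdot2^{-j}$.

\medskip\noindent{\bf Claim 2.} $\E\,\#\cK^*\le CJ_*\,j^2n\log(2jn)\log K$.

\smallskip\noindent{\bf Proof of Claim 2.} Write $h=h(\cF^*)$ and $t=t(\cF^*)$. There are at most $2jnh$ generators. By Lemma \ref{count}, the lengths of the nonzero elements of $\Xi(\cF^*)$ lie in at most $Cjn\log(2jn)\,h^2$ dyadic intervals. The inequality $\sigma(s)>t$ means $t<s<t^{-2}$. So each of these intervals contributes at most $3\log_2(1/t)+2\le Cjh\log K$ integers to $\cK^*$. Finally $\E\,h^3\le J_*$, because $h$ is the maximum of $2jn$ variables with third moment at most $J$, all equal to $1$ if $J=1$.

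\medskip\noindent{\bf Claim 3.} $\displaystyle\E\sum_{k\in\cK}\prod_{a}\|V_a\|_{(k)}\le\Big(\kappa+C_0K\sqrt{q/n}\Big)^j\,\E\,\#\cK^*$.

\smallskip\noindent{\bf Proof of Claim 3.} Let $\E'$ be the expectation in the primed variables. Since $\|V\|_{(k)}\le\kappa$, and the $V_a'$ are independent with mean $V$,
\[
\prod_a\|V_a\|_{(k)}\le\prod_a\big(\kappa+\|V_a-V\|_{(k)}\big)\le\E'\prod_a\big(\kappa+\|V_a-V'_a\|_{(k)}\big).
\]
The set $\cK$ does not depend on the primed variables and is contained in $\cK^*$. The left-hand side of the claim is thus at most
\begin{equation}\label{ghost}
\E\sum_{k\in\cK^*}\prod_a\big(\kappa+\|V_a-V'_a\|_{(k)}\big).
\end{equation}
Take independent random signs $\epsilon_{a,l}$, and exchange $b_{a,l}$ with $b'_{a,l}$ whenever $\epsilon_{a,l}=-1$. This changes neither the joint law of the sample nor the set $\cK^*$. Different factors involve different signs. Therefore \eqref{ghost} equals
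\[
\E\sum_{k\in\cK^*}\prod_a\Big(\kappa+\E_\epsilon\Big\|\frac1n\sum_l\epsilon_{a,l}(b_{a,l}-b'_{a,l})\Big\|_{(k)}\Big).
\]
Apply Khintchine's inequality to each matrix entry at each point $x$, and integrate against $\nu_k$. As $|b_{a,l}-b'_{a,l}|\le2K$, every inner expectation is at most $C_0K\sqrt{q/n}$. This proves Claim 3.

\medskip
To conclude, sum \eqref{jensen} over $k$. Use Claim 1 for $k\notin\cK$, and use \eqref{H1} with Claims 2 and 3 for $k\in\cK$.
\end{proof}

\section{Summability of the approximate correctors}\label{dini}

\begin{prop}\label{sumE}
Let $A$ satisfy \eqref{ell} and be a $(K,J)$-superposition, $K\ge2$. For any $1$-Lipschitz functions $\psi^k$ vanishing at the origin,
\[
\sum_{k\in\Z}\cE(A_{2^{-k}},\psi^k)\le
\begin{cases}CK^2\log^2K&\text{if }J=1,\\ CJK^4\log^2K&\text{in general.}\end{cases}
\]
\end{prop}

\begin{proof}
Since $A^*$ satisfies the same hypotheses, it is enough to bound $\sum_k[\Theta^{A_{2^{-k}},P}]_{\psi^k}$ for a fixed unit vector $P$. Fix $j\ge1$ and put $q:=j/\vartheta\ge4$. Consider the $j$-linear map
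\[
\Lambda_j(V_1,\dots,V_j):=\nabla(1-\Delta)^{-1}\,V_1\cR V_2\cR\cdots\cR V_jP .
\]
The constant $P$ has norm $1$ in $L^s(\nu)$ for $1/s=1/2-j/q=1/2-\vartheta$. By H\"older's inequality, each multiplication by a field in $L^q(\nu)$ increases $1/s$ by $1/q$. All the exponents so obtained lie in the range of \eqref{w1}, and the last one is $s=2$. Together with \eqref{w2} and \eqref{wave}, this gives
\begin{equation}\label{L1}
[\Lambda_j(V_1,\dots,V_j)]_{\psi^k}\le C_1(1+\eps)^j\prod_a\|V_a\|_{L^q(\nu)} .
\end{equation}
Now let $V_a=M_ae^{i\xi_a\cdot x}$ and $\eta=\xi_1+\dots+\xi_j$. Then $\Lambda_j(V_1,\dots,V_j)$ is a plane wave of frequency $\eta$ and amplitude at most $|\eta|(1+|\eta|^2)^{-1}\prod_a|M_a|$. By \eqref{wave}, after increasing $C_1$ if necessary,
\begin{equation}\label{L2}
[\Lambda_j(V_1,\dots,V_j)]_{\psi^k}\le C_1\,\sigma(|\eta|)\prod_a|M_a| .
\end{equation}
The constant $C_1$ does not depend on $j$ or $k$.

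Let $\nu_k$ be the image of $\nu$ under $y\mapsto2^{-k}y$, and put
\[
\Phi_k(V_1,\dots,V_j):=C_1^{-1}(1+\eps)^{-j}\big[\Lambda_j\big(V_1(2^{-k}\cdot),\dots,V_j(2^{-k}\cdot)\big)\big]_{\psi^k}.
\]
The estimates \eqref{L1} and \eqref{L2} yield \eqref{H1} and \eqref{H2}. The field $V=I-\lambda A$ is a $(2K,J)$-superposition, since adding a constant requires no new generator. We apply Proposition \ref{key} with
\[
n=n_j:=\big\lceil(2C_0K/\eps)^2q\big\rceil\le CK^2j ,
\]
and sum over $j$. By \eqref{defS} we obtain
\[
\sum_k[\Theta^{A_{2^{-k}},P}]_{\psi^k}\le C\sum_{j\ge1}(1+\eps)^j\Big(J_*\,j^2n_j\log(2jn_j)\log K\,(\kappa+\eps)^j+2^{-j}\Big).
\]
Both $(1+\eps)(\kappa+\eps)$ and $(1+\eps)/2$ are smaller than $1$, so the series converges. Inserting $n_j\le CK^2j$ and the value of $J_*$ gives the two bounds.
\end{proof}

\section{The Lipschitz estimate}\label{lip}

We treat two situations at the same time.
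\begin{itemize}
\item[(I)] \emph{Interior.} Here $D=B_1$, $\psi=0$, and $\cP$ is the space of affine maps into $\C^N$.
\item[(II)] \emph{Boundary.} Here $D=D_\psi$ and $\cP=\{c\,\phi_\psi:c\in\C^N\}$, where $\phi_\psi(x):=(x_d-\psi(x'))_+$.
\end{itemize}
In both cases $H_D$ denotes the space of $v\in H^1(B_1)$ that vanish a.e.\ outside $D$. Elements of $H_D$ with compact support in $B_1$ belong to $H^1_0(D)$, so Caccioppoli's inequality holds for solutions in $H_D$.

\subsection{Improvement of flatness}

\begin{lem}\label{step}
There are $\eps_0>0$ and a dyadic number $\theta\le1/4$ with the following property. Assume \eqref{ell} and $\cE(A,\psi)+\operatorname{Lip}\psi\le\eps_0$. If $v\in H_D$ solves $\dv(A\nabla v)=0$ in $D$, then
\[
\|v-\ell\|_\theta\le\frac\theta4\,\|v\|_1\qquad\text{for some }\ell\in\cP .
\]
\end{lem}

\begin{proof}
We use compactness and the oscillating test functions of Murat and Tartar \cite{MT}. Consider sequences $A^n,\psi^n,v_n$ as in the statement, with $\|v_n\|_1=1$ and $\cE(A^n,\psi^n)+\operatorname{Lip}\psi^n\to0$. Put $O=B_{1/2}$ in case (I) and $O=B_{1/2}\cap\{x_d>0\}$ in case (II). By Caccioppoli's inequality, along a subsequence, $v_n\to v$ weakly in $H^1(B_{1/2})$ and strongly in $L^2(B_{1/2})$, and $A^n\nabla v_n\rightharpoonup\Sigma$ in $L^2(B_{1/2})$. Moreover $\dv\Sigma=0$ in $O$, and $v=0$ in $B_{1/2}\setminus O$.

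\medskip\noindent{\bf Claim.} $\Sigma=\bar A\nabla v$ in $O$, where $\bar A$ is constant, $|\bar A|\le C$ and $\re\langle\bar AP,P\rangle\ge\lambda|P|^2$.

\smallskip\noindent{\bf Proof of the Claim.} Let $S_n,\Theta_n,\chi_n$ be given by \eqref{defS} for the adjoint $(A^n)^*$ and a matrix $P$. Put $w_n=Px+\chi_n$ and $Q_n=(A^n)^*\nabla w_n$. We have $\Theta_n\to0$ and $\chi_n\to0$ in $L^2(B_1)$. By \eqref{corr} and \eqref{corrb}, in $B_1$,
\[
w_n\rightharpoonup Px\ \text{ in }H^1,\qquad \dv Q_n\to0\ \text{ in }L^2,\qquad \nabla S_n\to0\ \text{ in }\mathcal D' .
\]
Since $\lambda Q_n=P+\nabla\chi_n-S_n$, along a further subsequence $Q_n$ converges weakly in $L^2(B_1)$ to a constant, for every $P$. This constant is linear in $P$ and bounded by $C|P|$. We call it $\bar A^*P$.

The product of a weakly convergent gradient with a weakly convergent field whose divergence tends to zero in $L^2$ converges in $\mathcal D'$ to the product of the limits. This follows from an integration by parts and Rellich's theorem. We may thus pass to the limit, locally in $O$, in
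\[
\langle A^n\nabla v_n,\nabla w_n\rangle=\langle\nabla v_n,Q_n\rangle,\qquad \re\langle Q_n,\nabla w_n\rangle\ge\lambda|\nabla w_n|^2 .
\]
We get $\langle\Sigma,P\rangle=\langle\nabla v,\bar A^*P\rangle$ and, by lower semicontinuity, $\re\langle\bar A^*P,P\rangle\ge\lambda|P|^2$. This proves the Claim.

\medskip
Solutions of elliptic systems with constant coefficients satisfy $C^2$ estimates in the interior and up to a flat boundary on which they vanish \cite{Gia}. Hence $|v-\ell|\le C_2|x|^2$ in $B_{1/4}$, where $C_2=C_2(d,N,\lambda)$, and $\ell$ is affine in case (I) and of the form $c\,(x_d)_+$ in case (II). Fix a dyadic $\theta\le1/4$ with $C_2\theta\le1/8$. Since $\phi_{\psi^n}\to(x_d)_+$ uniformly, the conclusion of the lemma holds for $v_n$ when $n$ is large along the subsequence. So for this $\theta$ there is no sequence of counterexamples with $\eps_0\to0$.
\end{proof}

\subsection{Iteration}

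From now on constants may also depend on $p$ and $\alpha$. In case (I) we put $g=0$ and $\alpha=1$. In case (II) we assume that $g\in C^{1,\alpha}(\overline{B_1})$, $\nabla\psi(0)=0$ and $[\nabla\psi]_{C^\alpha}\le1$.

\begin{prop}\label{iter}
Assume \eqref{ell}, and let $u\in g+H_D$ solve \eqref{eq} in $D$. Put
\[
G:=\|\nabla g\|_{C^\alpha(B_1)}+\|f\|_{L^p(D)},\qquad \cD:=\sum_{k\ge0}\cE(A_{2^{-k}},\psi_{2^{-k}}).
\]
For each $0<r\le1$ there is a constant $c_r\in\C^N$, equal to zero in case (II), such that
\[
\|u-g-c_r\|_r\le e^{C(1+\cD)}\,r\,\big(\|u-g\|_1+G\big).
\]
\end{prop}

\begin{proof}
The \emph{slope} of $\ell\in g+\cP$ is $\nabla\ell$ in case (I). In case (II), the slope of $\ell=g+c\phi_\psi$ is $\nabla g(0)+c\otimes e_d$. If $\ell,\ell'$ have slopes $P,P'$, then
\begin{equation}\label{slope}
|\nabla\ell-P|\le Cr^\alpha(|P|+G)\ \text{ in }D\cap B_r,\qquad |P-P'|\le Cr^{-1}\|\ell-\ell'\|_r .
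\end{equation}
For $r=\theta^k$, let $\ell_k\in g+\cP$ minimize $\|u-\ell\|_r$, and let $P_k$ be its slope. With $\beta:=\min(\alpha,1-d/p)$, put
\[
E_k:=r^{-1}\|u-\ell_k\|_r,\qquad \delta_k:=\cE(A_r,\psi_r)+r^\beta .
\]
Then $\sum_k\delta_k\le\cD+C$. By minimality and \eqref{slope}, for some $C_3\ge1$,
\begin{equation}\label{triv}
E_{k+1}\le C_3E_k,\qquad |P_{k+1}-P_k|\le C_3E_k .
\end{equation}

\noindent{\bf Claim.} $E_{k+1}\le\frac14E_k+C\delta_k(E_k+|P_k|+G)$.

\smallskip\noindent{\bf Proof of the Claim.} If $\delta_k>\eps_0$, this follows from \eqref{triv}. Otherwise we rescale, replacing $A,\psi,u,\ell_k,f$ by
\[
A_r,\quad\psi_r,\quad u(r\,\cdot)/r,\quad\ell_k(r\,\cdot)/r,\quad rf(r\,\cdot),
\]
and we keep the same letters. Now $\|u-\ell_k\|_1=E_k$, $\|f\|_{L^2(D)}\le Cr^\beta G$ and $\operatorname{Lip}\psi\le r^\alpha$. In particular Lemma \ref{step} applies.

Write $Y:=\delta_k(|P_k|+G)$ and $\chi:=\chi^{A,P_k}$. By \eqref{chiE} we have $\|\chi\|_{L^2(B_1)}\le CY$, and there is $\omega$ with
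\[
\|\omega\|_{H^1(B_1)}\le CY,\qquad(\chi-\omega)\mathbf 1_D\in H_D .
\]
In case (I) we take $\omega=0$. By \eqref{corr}, the function $w:=u-\ell_k-(\chi-\omega)\mathbf 1_D\in H_D$ satisfies
\[
-\dv(A\nabla w)=f+\lambda^{-1}\chi+\dv A(\nabla\ell_k-P_k-\nabla\omega)\qquad\text{in }D .
\]
Let $z\in H^1_0(D)$ solve the same equation, and extend it by zero. The energy estimate and \eqref{slope} give $\|z\|_{H^1(B_1)}\le CY$. Thus $v:=w-z\in H_D$ solves the homogeneous equation in $D$, and $\|v-(u-\ell_k)\|_1\le CY$. If $\ell\in\cP$ is given by Lemma \ref{step}, then
\[
E_{k+1}\le\theta^{-1}\|u-\ell_k-\ell\|_\theta\le\tfrac14\|v\|_1+CY\le\tfrac14E_k+CY .
\]
This proves the Claim.

\medskip
Put $X_k:=|P_k|+G+2C_3E_k$. The Claim and \eqref{triv} give $X_{k+1}\le(1+C\delta_k)X_k$. Comparing $\ell_0$ with $g$, we find $X_0\le C(\|u-g\|_1+G)$. Hence
\[
\sup_kX_k\le e^{C(1+\cD)}\big(\|u-g\|_1+G\big).
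\]
For $\theta^{k+1}<r\le\theta^k$, take $c_r:=(\ell_k-g)(0)$, which vanishes in case (II). Then $\|u-g-c_r\|_r\le CrX_k$, and the proof is complete.
\end{proof}

\subsection{Proof of Theorems \ref{main}, \ref{bdry} and \ref{sums}}

By Lemma \ref{sup} and Proposition \ref{sumE}, the quantity $\cD$ is bounded uniformly over all translations, rotations and dilations of $A$, and over all $\psi$. The bound is $\cD_0=CK^2\log^2K$ in Theorems \ref{main} and \ref{bdry}. In Theorem \ref{sums} it is a constant $\cD_0$ depending also on $m,\tau,K$. It suffices to prove \eqref{int} and \eqref{glob} with the factor $e^{C(1+\cD_0)}$.

\medskip\noindent{\bf 1. Interior estimate.} Let $x_0\in B_{R/2}$ be a Lebesgue point of $\nabla u$, and rescale $B_{R/2}(x_0)$ to $B_1$. Caccioppoli's inequality and case (I) of Proposition \ref{iter} give, for all $r\le1$,
\[
\|\nabla u\|_{r/2}\le C\big(r^{-1}\|u-c_r\|_r+r\|f\|_r\big)\le e^{C(1+\cD_0)}\big(\|u\|_1+\|f\|_{L^p(B_1)}\big).
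\]
Letting $r\to0$ and scaling back, we obtain \eqref{int}.

\medskip\noindent{\bf 2. Global estimate.} Constants now depend on $\Omega$ as well. Let $Z:=\|f\|_{L^p(\Omega)}+\|g\|_{C^{1,\alpha}}$, and extend $u$ by $g$ outside $\Omega$. The energy estimate gives $\|u-g\|_{H^1(\R^d)}\le CZ$. There is $r_0=r_0(\Omega)>0$ such that, for each $x_0\in\partial\Omega$, a rigid motion and a dilation map $\Omega\cap B_{r_0}(x_0)$ onto a set $D_\psi$ as in case (II). Proposition \ref{iter} yields
\begin{equation}\label{bd}
r^{-d/2}\|u-g\|_{L^2(B_r(x_0))}\le e^{C(1+\cD_0)}\,r\,Z,\qquad 0<r\le r_0 .
\end{equation}
Let $x\in\Omega$ and $s=\operatorname{dist}(x,\partial\Omega)$. If $s\le r_0/2$, use \eqref{bd} with $r=2s$ at a nearest boundary point. If $s>r_0/2$, use the energy estimate. In both cases
\[
s^{-1-d/2}\|u-g(x)\|_{L^2(B_s(x))}\le e^{C(1+\cD_0)}Z .
\]
The interior estimate for $u-g(x)$ in $B_s(x)$ now gives \eqref{glob}.\hfill$\Box$

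\section{Examples}\label{ex}

The examples are scalar and real.

\medskip\noindent{\bf 1. Very slow recurrence.} Let $\xi_l$ be any bounded sequence of rationally independent vectors, and let
\[
a(x)=\sum_{l\ge1}\frac{\cos(\xi_l\cdot x)}{l\log^2(l+1)} .
\]
Corollary \ref{cor} applies to $A=(\frac12+ca)I$ for small $c>0$. By Kronecker's theorem, changing the signs of finitely many terms produces a uniform limit of translates of $a$, and $\|\sum_lc_l\cos(\xi_l\cdot x)\|_{L^\infty}=\sum_l|c_l|$ for finite real sums. There are $e^{cL}$ sign patterns on $L<l\le2L$ which differ pairwise in at least $L/4$ places. The corresponding functions are $c(\log L)^{-2}$-separated in $L^\infty$.

On the other hand $a$ is Lipschitz, so its translates with $|z|\le R$ can be covered by $(CR/\delta)^d$ balls of radius $\delta$. Taking $L$ to be a large multiple of $\log R$ gives $\rho(R)\ge c(\log\log R)^{-2}$ for large $R$. Thus the hypothesis of Theorem \ref{ASthm} fails for every choice of such frequencies.

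Measuring translates in the mean square sense does not make the family small either. The same functions are $cL^{-1/2}(\log L)^{-2}$-separated in that sense, so a cover by balls of radius $\delta$ needs at least $\exp(\delta^{-2+o(1)})$ balls.

\medskip\noindent{\bf 2. Integrability of $\widehat A$ cannot be relaxed.} We use radial coefficients of the type considered in \cite{Mey,JMV}:
\[
A(x)=I-\beta(|x|)\Big(I-\frac{x\otimes x}{|x|^2}\Big),\qquad 0\le\beta\le\tfrac12 .
\]
Away from the origin, $u=\varphi(|x|)\,x_1/|x|$ solves $\dv(A\nabla u)=0$ if and only if
\begin{equation}\label{ode}
r^2\varphi''+(d-1)r\varphi'=(d-1)(1-\beta)\varphi .
\end{equation}
Let $\beta$ be smooth for $r>0$, zero for large $r$, and equal to $d/\big((d-1)\log(1/r)\big)$ near $0$. Then $u=x_1\log(1/|x|)$ is an $H^1$ solution near the origin, and it is not Lipschitz. The field $A$ is continuous, $A-I$ has compact support, and its derivatives of order $s$ are $O(|x|^{-s})$. Hence $|\widehat{A-I}(\xi)|\le C(1+|\xi|)^{-d}$. So $L^1$ cannot be replaced in Theorem \ref{main} by weak $L^1$, or by $L^s$ for any $s>1$.

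\medskip\noindent{\bf 3. The constant is at least exponential.} Let $\varsigma$ be smooth and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Take $\beta(r)=\frac12\big(\varsigma(r)-\varsigma(2^nr)\big)$. Then $A-I$ is a sum of $n$ dilates of one test function, so $\|A\|_\W\le Cn$. Let $\varphi$ solve \eqref{ode} with $\varphi(r)=r$ near $0$. The function $y=r\varphi'/\varphi$ satisfies
\[
ry'=(d-1)(1-\beta)-(d-2)y-y^2 .
\]
It stays in $(0,1]$. On $[2^{1-n},1]$, where $\beta=\frac12$, it is attracted to a fixed root $y_0<1$, so it falls below $(1+y_0)/2$ after a bounded time in the variable $\log r$. Therefore $\sup_{B_1}|u|=\varphi(1)\le Ce^{-cn}$, whereas $|\nabla u(0)|=1$. The factor in \eqref{int} must be at least $ce^{cK}$. We do not know whether $e^{CK}$ suffices.

\section{Appendix}\label{app}

We prove Lemma \ref{weight}. Let $0<\gamma\le1/4$ and $\varrho(x)=e^{-\gamma|x|}$, so that $\varrho(x)\le e^{\gamma|x-y|}\varrho(y)$. By density we may take $F\in C_c^\infty$.

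\medskip\noindent{\bf 1.} The kernel $\Gamma$ of $(1-\Delta)^{-1}$ satisfies $|\nabla\Gamma(x)|\le C|x|^{1-d}e^{-|x|/2}$, and $|\nabla^2\Gamma(x)|\le Ce^{-|x|/2}$ for $|x|\ge1$. By Young's inequality, $\nabla(1-\Delta)^{-1}$ is bounded on $L^2(\nu)$. By Mikhlin's theorem, $T=\nabla^2(1-\Delta)^{-1}$ is bounded on $L^s(dx)$ for $s=2,4$. On a unit cube $Q$ we have
\[
|TF|\le|T(F\mathbf 1_{3Q})|+Ce^{-|\cdot|/2}*|F| ,
\]
and $\varrho$ is comparable to a constant on $3Q$. Summing over a tiling by unit cubes, we see that $T$ is bounded on $L^2(\nu)$ and $L^4(\nu)$, uniformly in $\gamma$. This gives \eqref{w2}. It also gives $\|\cR\|_{L^4(\nu)\to L^4(\nu)}\le C_4$, with $C_4\ge1$ independent of $\gamma$.

\medskip\noindent{\bf 2.} Let $v=-\dv(1-\Delta)^{-1}F$, so that $\nabla v=\cR F$ and $v-\Delta v=-\dv F$. Denote by $a,b,e$ the $L^2(\nu)$ norms of $\nabla v,v,F$. Testing with $\varrho v$ and using $|\nabla\varrho|\le\gamma\varrho$, we find
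\[
a^2+b^2\le ea+\gamma(e+a)b\le ea+b^2+\tfrac14\gamma^2(e+a)^2 .
\]
If $a\ge e$, this gives $a^2\le ea+\gamma^2a^2$. Hence $\|\cR\|_{L^2(\nu)\to L^2(\nu)}\le(1-\gamma^2)^{-1}$.

\medskip\noindent{\bf 3.} By the Riesz--Thorin theorem for functions with values in a Hilbert space, the norm of $\cR$ on $L^s(\nu)$ is at most $(1-\gamma^2)^{-1}C_4^{4\vartheta}$ whenever $\frac12-\vartheta\le\frac1s\le\frac12$ and $\vartheta\le\frac14$. Choosing $\gamma$ and $\vartheta$ small, we obtain \eqref{w1}.\hfill$\Box$

\end{document}
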